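\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{fact}[prop]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{ques}{Question}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\RG}{RG}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\cd}{cd}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\dbl}{[\![}
\newcommand{\dbr}{]\!]}
\newcommand{\bad}{\mathfrak{b}}

\title[Free subgroups of pro-$p$ groups]{Free subgroups of pro-$p$ groups of positive rank gradient and of Koszul pro-$p$ groups}
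\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finitely generated pro-$p$ group has positive rank gradient if the number of generators of its open subgroups grows linearly with the index. We prove that every such group contains a non-abelian free pro-$p$ subgroup. More precisely, almost every $k$-tuple generates either an open subgroup or a free pro-$p$ group of rank $k$ (see Thm~A). A similar perturbation argument shows that a finitely generated pro-$p$ group whose graded group algebra has finite global dimension is $p$-adic analytic or contains a non-abelian free pro-$p$ subgroup (see Thm~B). This proves the Tits alternative conjectured by Quadrelli, Snopce and Vannacci in the case of Koszul cohomology (see Thm~C).
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Following \cite{lackenby}, the {\it rank gradient} of a finitely generated pro-$p$ group $G$ is
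\[
\RG(G)=\inf_U\frac{d(U)-1}{|G:U|},
\]
where $U$ runs over the open subgroups of $G$, and $d(U)$ is the minimal number of generators of $U$. A free pro-$p$ group of rank $k$ has rank gradient $k-1$. For abstract groups, positive rank gradient does not force the existence of free subgroups: D.~Osin \cite{osin} and J.-C.~Schlage-Puchta \cite{sp} constructed residually finite torsion groups with this property. For pro-$p$ groups the corresponding problem has, to our knowledge, remained open (see \cite{bsp} and \cite{nikolov}).

\begin{ques}
Does every finitely generated pro-$p$ group of positive rank gradient contain a non-abelian free pro-$p$ subgroup?
\end{ques}

Our main purpose is to show that the answer is positive, and that such subgroups can be found by choosing elements at random. The following theorem is proved in \S\ref{subsec:A}.

\begin{thmA}
Let $G$ be a finitely generated pro-$p$ group with $\RG(G)>0$, and let $k\geq1$. Outside a meagre subset of $G^k$ of Haar measure zero, every $k$-tuple generates either an open subgroup or a free pro-$p$ group of rank $k$. In particular, $G$ contains a non-abelian free pro-$p$ subgroup.
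\end{thmA}

If $G$ is finitely presented, its open subgroups of large index satisfy the Golod--Shafarevich condition, and the last assertion follows from a theorem of E.~Zelmanov \cite{zelmanov}. Without a bound on the relations, the best result known to us is due to N.~Nikolov \cite{nikolov}, who proved that $G$ contains a dense non-abelian {\it abstract} free subgroup. That conclusion also holds for the congruence subgroups of $\mathrm{SL}_2(\Z_p)$, which have no non-abelian free pro-$p$ subgroups. Random abstract free subgroups of Demushkin groups and of free pro-$p$ products are studied in \cite{kotvw}.

Our starting point is C.~Quadrelli's Tits alternative for Bloch-Kato pro-$p$ groups \cite[Theorem 4.6]{quadrelli}. There the free subgroup is {\it properly embedded} in a finitely generated subgroup: it is generated by two members of a minimal generating set, chosen so that they satisfy no relation of degree two. The Bloch-Kato hypothesis then excludes all other relations. We also select a few members of a large generating set, and show that most choices satisfy no relation of small degree. To pass from small degrees to all degrees we perturb a given tuple, and test the perturbation in a quotient in which the tuple itself has been killed.

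Motivated by the same theorem, C.~Quadrelli, I.~Snopce and M.~Vannacci conjectured that, for $p$ odd, a finitely generated pro-$p$ group with quadratic $\F_p$-cohomology is either uniform or contains a non-abelian free pro-$p$ subgroup \cite{qsv}. Here nothing is assumed about the cohomology of subgroups. They verified this for mild groups and for generalised right-angled Artin pro-$p$ groups. In section \ref{sec:koszul} we prove the following, where $\gr\F_p\dbl G\dbr$ is formed with respect to the powers of the augmentation ideal.

\begin{thmB}
Let $G$ be a finitely generated pro-$p$ group such that $\gr\F_p\dbl G\dbr$ has finite global dimension. Then either $G$ is $p$-adic analytic, or for every $k\geq1$ there is an open subgroup $U$ of $G$ such that every tuple outside a meagre subset of $U^k$ generates a free pro-$p$ group of rank $k$.
\end{thmB}

\begin{thmC}
Let $p$ be odd, and let $G$ be a finitely generated pro-$p$ group such that $H^\bullet(G,\F_p)$ is a Koszul algebra. Then either $G$ is uniform, or $G$ contains a non-abelian free pro-$p$ subgroup.
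\end{thmC}

Theorem~C has no restriction on the cohomological dimension, whereas mild groups have dimension two. It does not settle the conjecture of \cite{qsv} for groups whose cohomology is quadratic but not Koszul. For the role of Koszulity in Galois theory see \cite{pv} and \cite[\S1.3]{bq}.

Several other ideas are borrowed. The use of Baire's theorem to turn the absence of free subgroups into an identity is due to J.~Wilson and E.~Zelmanov \cite{wz,zelmanov}. Placing a finitely generated subgroup in an open subgroup with many more generators is a familiar device for groups of positive rank gradient, see for instance \cite{shusterman}. Proposition \ref{prop:square} adapts a dimension count from rational homotopy theory \cite[\S33]{fht}. The reduction and counting of words in \S\S\ref{subsec:words}--\ref{subsec:B} follows Yu.~Razmyslov's estimate for the codimensions of varieties of Lie algebras \cite{razmyslov}. We prove these in the form in which they are used.

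\section{Preliminaries}\label{sec:prelim}

Subgroups are closed, and generation is meant topologically. The normalised Haar measure of a profinite group is denoted by $\mu$. We write $\Phi^0(G)=G$ and $\Phi^{i+1}(G)=\Phi(\Phi^i(G))$ for the Frattini series. If $U$ is open in a finitely generated pro-$p$ group $G$, one has Schreier's inequality
\begin{equation}\label{eq:schreier}
d(U)-1\leq(d(G)-1)\,|G:U|,
\end{equation}
with equality if $G$ is free.

Let $I$ be the augmentation ideal of $\F_p\dbl G\dbr$, with $G$ finitely generated. The Zassenhaus subgroups $G_{(n)}=G\cap(1+I^n)$ form a basis of open neighbourhoods of $1$. Put
\[
R=\gr\F_p\dbl G\dbr=\bigoplus_{n\geq0}I^n/I^{n+1},\qquad
L=\bigoplus_{n\geq1}L_n,\qquad L_n=G_{(n)}/G_{(n+1)}.
\]
The maps $g\mapsto g-1$ embed $L$ in $R$ as a restricted Lie algebra, and $R$ is its restricted enveloping algebra \cite[Chapter 12]{ddms}. If $L_n=0$ for some $n\geq1$, then $G$ has finite rank, and hence is $p$-adic analytic \cite[Theorem 11.4]{ddms}. Since each $L_n$ is elementary abelian, one has $\Phi^n(G)\leq G_{(n+1)}$.

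\bigskip

Fix $k\geq1$, and let $F$ be the free pro-$p$ group on $\xi_1,\ldots,\xi_k$. We identify $\F_p\dbl F\dbr$ with the algebra of non-commutative power series in the variables $X_i=\xi_i-1$. For $r\in F\smallsetminus\{1\}$, the {\it initial form} of $r$ is the non-zero homogeneous component of $r-1$ of lowest degree.

For $g\in G^k$ let $r(g)$ be the image of $r\in F$ under the homomorphism $\xi_i\mapsto g_i$. Given a non-zero homogeneous polynomial $f\in\F_p\langle X_1,\ldots,X_k\rangle$ of positive degree, put
\[
Z_f(G)=\left\{\,g\in G^k\mid r(g)=1\text{ for some $r\in F$ with initial form $f$}\,\right\}.
\]
The relation $r$ may depend on $g$. Although $F$ is uncountable, there are only countably many sets $Z_f(G)$.

\begin{fact}\label{fact:Z}
\begin{itemize}
\item[(i)] The set $Z_f(G)$ is closed in $G^k$.
\item[(ii)] If $H\leq G$, and $\pi\colon H\to\Gamma$ is a homomorphism of pro-$p$ groups, then $\pi$ maps $Z_f(G)\cap H^k$ into $Z_f(\Gamma)$.
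\item[(iii)] A tuple which lies in no $Z_f(G)$ generates a free pro-$p$ group of rank $k$.
\end{itemize}
\end{fact}

\begin{proof}
The elements of $F$ with initial form $f$ make up a compact set, and the map $(r,g)\mapsto r(g)$ is continuous. Thus $Z_f(G)$ is the projection of a compact set. Statement (ii) is clear, and in (iii) the homomorphism $r\mapsto r(g)$ is injective.
\end{proof}

\section{Pro-$p$ groups of positive rank gradient}\label{sec:rg}

Throughout this section $f$ is a non-zero homogeneous polynomial of degree $m\geq1$, and
\[
q=|F:\Phi^m(F)|.
\]
Note that $q$ depends only on $p$, $k$ and $m$.

\subsection{Relations and Schreier's formula}
A relation of bounded degree causes a definite loss in \eqref{eq:schreier}.

\begin{lem}\label{lem:loss}
Let $H$ be a pro-$p$ group generated by a tuple $g\in Z_f(H)$. Then $H$ has an open subgroup $H_0$ such that
\[
d(H_1)-1\leq\left(k-1-\frac1q\right)|H:H_1|
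\]
for every open subgroup $H_1$ of $H_0$.
\end{lem}

\begin{proof}
Write $H=F/S$ by means of $g$. The subgroup $S$ is not contained in $F_{(m+1)}$, and hence not in $\Phi^m(F)$. Let $i<m$ be the largest integer such that $S\leq\Phi^i(F)$. Then $H_0=\Phi^i(F)/S$ has index $b=|F:\Phi^i(F)|\leq q$ in $H$. As $S$ is not contained in the Frattini subgroup of $\Phi^i(F)$,
\[
d(H_0)-1\leq d(\Phi^i(F))-2=(k-1)b-1\leq\left(k-1-\frac1q\right)b.
\]
Now apply \eqref{eq:schreier} to $H_1\leq H_0$.
\end{proof}

We will detect this loss by counting continuous $1$-cocycles.

\begin{fact}\label{fact:cocycles}
If $N$ is an open subgroup of a finitely generated pro-$p$ group $H$, then
\[
\dim Z^1(H,\F_p[H/N])=d(N)+|H:N|-1.
\]
\end{fact}

\begin{proof}
By Shapiro's lemma, $H^1(H,\F_p[H/N])\cong H^1(N,\F_p)$ has dimension $d(N)$. The invariants of $\F_p[H/N]$ have dimension one, so the coboundaries have dimension $|H:N|-1$.
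\end{proof}

\subsection{Almost free pro-$p$ groups}
The next proposition says that, if \eqref{eq:schreier} is nearly an equality in a group with many generators, then few tuples satisfy a relation with initial form $f$.

\begin{prop}\label{prop:almostfree}
Let $\Gamma$ be a pro-$p$ group which can be generated by $d\geq k$ elements, and let $0\leq\delta\leq1$. Suppose that
\[
d(N)\geq(1-\delta)\,d\,|\Gamma:N|
\]
for every open normal subgroup $N$ of $\Gamma$. Then for every integer $s\geq1$ one has
\[
\mu(Z_f(\Gamma))\leq kq\left(\delta+p^{-s}+\frac sd\right).
\]
\end{prop}

\begin{proof}
Put $\eta=\delta+p^{-s}+s/d$. Let $N$ be an open normal subgroup of index $a$, and let $A=\F_p[\Gamma/N]$. For $g_1,\ldots,g_j\in\Gamma$, let $\nu_N(g_1,\ldots,g_j)$ be the rank of the evaluation map
\[
Z^1(\Gamma,A)\longrightarrow A^j,\qquad c\longmapsto(c(g_1),\ldots,c(g_j)).
\]
Since $Z^1(\Gamma,A)$ is finite, $\nu_N$ is locally constant on $\Gamma^j$. Let $e_j$ be its mean value, with $e_0=0$.

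\medskip
\textit{Step 1:} We show that $e_k\geq k(1-\eta)a$. The difference
\[
\nu_N(g_1,\ldots,g_j)-\nu_N(g_1,\ldots,g_{j-1})
\]
is the dimension of the space of values $c(g_j)$, where $c$ runs over the cocycles vanishing at $g_1,\ldots,g_{j-1}$. Dropping the condition $c(g_1)=0$ can only enlarge this space. Taking mean values gives $e_j-e_{j-1}\leq e_{j-1}-e_{j-2}$ for $j\geq2$. So the sequence $(e_j)$ is concave, and
\[
e_k\geq\frac{k}{d+s}\,e_{d+s}.
\]
The group $\Gamma$ has fewer than $p^d$ maximal subgroups, all of index $p$. Hence $d+s$ random elements generate $\Gamma$ with probability at least $1-p^{-s}$. When they do, the evaluation map is injective, and by Fact \ref{fact:cocycles} its rank is at least $d(N)\geq(1-\delta)da$. Therefore
\[
e_k\geq k\,(1-\delta)(1-p^{-s})\frac{d}{d+s}\,a\geq k(1-\eta)a.
\]
In other words, the non-negative function $u_N=k-\nu_N/a$ on $\Gamma^k$ has mean value at most $k\eta$.

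\medskip
\textit{Step 2:} Let $g\in Z_f(\Gamma)$, let $H$ be the subgroup generated by $g$, and let $H_0$ be as in Lemma \ref{lem:loss}. Suppose that $N$ is so small that $H_1=H\cap N$ lies in $H_0$. Evaluation at $g$ factors through $Z^1(H,A)$. As an $H$-module, $A$ is the direct sum of $a/|H:H_1|$ copies of $\F_p[H/H_1]$. Thus Fact \ref{fact:cocycles} and Lemma \ref{lem:loss} give
\[
\nu_N(g)\leq a\left(1+\frac{d(H_1)-1}{|H:H_1|}\right)\leq a\left(k-\frac1q\right),
\]
i.e., $u_N(g)\geq1/q$.

\medskip
\textit{Step 3:} Let $N$ run through a descending sequence of open normal subgroups with trivial intersection. By Step 2, $\liminf u_N\geq1/q$ on $Z_f(\Gamma)$. By Step 1 and Fatou's lemma, $\mu(Z_f(\Gamma))/q\leq k\eta$.
\end{proof}

Groups as in Proposition \ref{prop:almostfree} can be attached to every finitely generated subgroup $K$ of infinite index. The point is to minimise $(d(U)-1)/|G:U|$ only over those open subgroups $U$ which contain $K$. The resulting infimum need not be compared with $\RG(G)$; it only has to be positive.

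\begin{prop}\label{prop:density}
Let $G$ be a finitely generated pro-$p$ group with $\RG(G)>0$, and let $(V_n)$ be a descending sequence of open normal subgroups with trivial intersection. If $x\in G^k$ generates a subgroup of infinite index, then
\[
\lim_{n\to\infty}\frac{\mu(Z_f(G)\cap xV_n^k)}{\mu(V_n^k)}=0.
\]
\end{prop}

\begin{proof}
Let $K$ be the subgroup generated by $x$, and put $U_n=KV_n$ and $d_n=d(U_n)$. By \eqref{eq:schreier} the numbers $(d_n-1)/|G:U_n|$ decrease to a limit $\rho\geq\RG(G)>0$. Since $K$ has infinite index, $|G:U_n|$ and $d_n$ tend to infinity. Consequently the positive numbers
\[
\delta_n=1-\frac{\rho\,|G:U_n|-k}{d_n}
\]
tend to zero. Every open subgroup $W$ containing $K$ contains some $U_n$, so \eqref{eq:schreier} also yields
\begin{equation}\label{eq:relative}
d(W)-1\geq\rho\,|G:W|.
\end{equation}

Let $M_n$ be the normal closure of $K$ in $U_n$, and let $\Gamma_n=U_n/M_n$. This group can be generated by $d_n$ elements. Let $N=W/M_n$ be an open normal subgroup of $\Gamma_n$. As a normal subgroup of $W$, the group $M_n$ is generated by $k|U_n:W|$ conjugates of the elements $x_i$. Its image in $W/\Phi(W)$ therefore has dimension at most $k|U_n:W|$. Since $W$ contains $K$, \eqref{eq:relative} gives
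\[
d(N)\geq d(W)-k|U_n:W|\geq(\rho\,|G:U_n|-k)\,|U_n:W|=(1-\delta_n)\,d_n\,|\Gamma_n:N|.
\]
Thus Proposition \ref{prop:almostfree} applies to $\Gamma_n$ for all large $n$.

The projection $V_n\to\Gamma_n$ is surjective, and each $x_i$ has trivial image in $\Gamma_n$. Hence the projection $xV_n^k\to\Gamma_n^k$ carries the uniform measure to the Haar measure. By Fact \ref{fact:Z}(ii),
\[
\frac{\mu(Z_f(G)\cap xV_n^k)}{\mu(V_n^k)}\leq\mu(Z_f(\Gamma_n))\leq kq\left(\delta_n+p^{-s}+\frac s{d_n}\right)
\]
for every $s\geq1$. Let first $n$, and then $s$, tend to infinity.
\end{proof}

\subsection{Proof of Theorem A}\label{subsec:A}

\begin{proof}[Proof of Theorem A]
Let $O\subseteq G^k$ be the set of tuples which generate an open subgroup. If $g$ generates the open subgroup $H$, so does every tuple in the open set $g\Phi(H)^k$. Hence $O$ is open, and $Z_f(G)\smallsetminus O$ is closed for every $f$.

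Choose $(V_n)$ as in Proposition \ref{prop:density}. The cosets of the groups $V_n^k$ generate the Borel $\sigma$-algebra of $G^k$. By the martingale convergence theorem, the ratio in that proposition tends to $1$ for almost every $x\in Z_f(G)$. But it tends to $0$ for every $x\notin O$. So $Z_f(G)\smallsetminus O$ has measure zero. Being closed, it is also nowhere dense. The first assertion follows from Fact \ref{fact:Z}(iii), by taking the union over the countably many $f$.

As $\RG(G)>0$, the group $G$ is infinite. So it has an open subgroup $V$ with $\RG(G)\,|G:V|>k-1$. Every open subgroup $U$ of $V$ satisfies
\[
d(U)-1\geq\RG(G)\,|G:U|>k-1,
\]
and thus $V^k\cap O=\emptyset$. Hence almost every tuple in $V^k$ generates a free pro-$p$ group of rank $k$. For $k=2$ this gives the last assertion.
\end{proof}

We record the last step, together with an immediate consequence.

\begin{cor}
Let $G$ be an infinite finitely generated pro-$p$ group.
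\begin{itemize}
\item[(i)] If $V$ is open in $G$ and $\RG(G)\,|G:V|>k-1$, then $k$ independent random elements of $V$ almost surely generate a free pro-$p$ group of rank $k$.
\item[(ii)] If $G$ satisfies a non-trivial pro-$p$ identity, then $\RG(G)=0$.
\end{itemize}
\end{cor}

\begin{example}
Let $p$ be odd, and let $G$ be the free pro-$p$ product of two cyclic groups of order $p$. The kernel of $G\to C_p\times C_p$ is free of rank $(p-1)^2$, so $\RG(G)=1-2/p>0$. With positive probability a pair generates $G$ itself, which is not free. Thus open subgroups cannot be omitted from Theorem~A.
\end{example}

\section{A Tits alternative for Koszul pro-$p$ groups}\label{sec:koszul}

In \S\S\ref{subsec:dim}--\ref{subsec:B}, $G$ is a finitely generated pro-$p$ group such that $R=\gr\F_p\dbl G\dbr$ has global dimension at most $n$, with $n\geq1$. We put
\[
C=4n(n+1).
\]
For a subspace $W$ of $L$, let $W^j\subseteq R$ be the span of the products of $j$ elements of $W$, and let $[W,W]\subseteq L$ be the span of the brackets of two elements of $W$.

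\subsection{Dimension of commutator spaces}\label{subsec:dim}
The argument of \cite{quadrelli} starts from one non-zero element in the kernel of the cup product on $\bigwedge^2H^1$. For a graded Lie algebra generated by $W$ in one degree, this kernel is dual to $[W,W]$. We need it to occupy a fixed proportion of the exterior square.

\begin{prop}\label{prop:square}
Let $N\geq1$, and let $W$ be a graded subspace of $L$ concentrated in the degrees $i$ with $N\leq i<N+N/(n+1)$. If $e=\dim W\geq2n$, then $\dim[W,W]\geq e^2/C$.
\end{prop}

\begin{proof}
Let $B\subseteq R$ be the subalgebra generated by $W$. It is the restricted enveloping algebra of a restricted Lie subalgebra of $L$. By the Poincar\'e--Birkhoff--Witt theorem $R$ is a free $B$-module, so a projective resolution of $\F_p$ over $R$ is also one over $B$. Hence $\Tor^B_{n+1}(\F_p,\F_p)=0$. We compute this group from the reduced bar complex $(B_+^{\otimes j})_{j\geq0}$, whose differential is the alternating sum of the maps multiplying two adjacent factors.

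The antisymmetrisation map
\[
\alt\colon\textstyle\bigwedge^jW\longrightarrow W^{\otimes j},\qquad
w_1\wedge\cdots\wedge w_j\longmapsto\sum_\sigma\mathrm{sgn}(\sigma)\,w_{\sigma(1)}\otimes\cdots\otimes w_{\sigma(j)},
\]
is injective in every characteristic. Define $\partial\colon\bigwedge^{n+1}W\to[W,W]\otimes\bigwedge^{n-1}W$ by
\[
\partial(w_1\wedge\cdots\wedge w_{n+1})=\sum_{a<b}(-1)^{a+b-1}[w_a,w_b]\otimes\bigwedge_{c\neq a,b}w_c.
\]
Multiplying the factors of $\alt(\omega)$ in positions $i$ and $i+1$ gives the tensor $(\mathrm{id}\otimes\alt)(\partial\omega)$, with its first factor moved to position $i$. So if $\partial\omega=0$, then $\alt(\omega)$ is a cycle, and hence a boundary.

All homogeneous components of $\alt(\omega)$ have internal degree less than $(n+2)N$, whereas $B_+^{\otimes(n+2)}$ vanishes in these degrees. Thus $\alt(\omega)=0$, and $\partial$ is injective. It follows that
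\[
\dim[W,W]\geq\binom e{n+1}\Big/\binom e{n-1}=\frac{(e-n)(e-n+1)}{n(n+1)}\geq\frac{e^2}C.\qedhere
\]
\end{proof}

\begin{cor}\label{cor:growth}
\begin{itemize}
\item[(i)] If $e=\dim L_N\geq2C$ and $j$ is a power of $2$, then
\[
\dim\left((L_N)^j\cap L_{jN}\right)\geq C(e/C)^j.
\]
\item[(ii)] If $G$ is not $p$-adic analytic, then the numbers $\dim L_N$ are unbounded.
\end{itemize}
\end{cor}

\begin{proof}
(i) Put $W_0=L_N$ and $W_{i+1}=[W_i,W_i]$. Then $W_i\subseteq(L_N)^{2^i}\cap L_{2^iN}$. By induction and Proposition \ref{prop:square}, $\dim W_{i+1}/C\geq(\dim W_i/C)^2\geq2$ for all $i$.

(ii) In this case $L_i\neq0$ for all $i\geq1$. Let $b=\lceil N/(n+1)\rceil$ and $W=L_N\oplus\cdots\oplus L_{N+b-1}$, so that $\dim W\geq b$. For large $N$, the space $[W,W]$ has dimension at least $b^2/C$, and it is spread over fewer than $2b$ degrees. So some $L_i$ has dimension at least $b/(2C)$.
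\end{proof}

\subsection{Counting words}\label{subsec:words}
Consider words without repeated letters in a totally ordered alphabet. Call a non-empty word {\it headed} if it begins with its largest letter. Call a word {\it $m$-reducible} if it has the form $\alpha z_1\cdots z_m\beta$, where $z_1,\ldots,z_m$ are headed and their first letters decrease. Let $t_m(j)$ be the number of orderings of $j$ given letters which are not $m$-reducible.

\begin{lem}\label{lem:words}
For every $m\geq1$ one has $\lim_{j\to\infty}(t_m(j)/j!)^{1/j}=0$.
\end{lem}

\begin{proof}
By cutting before each left-to-right maximum, one writes every word uniquely as a product $u_1\cdots u_l$ of headed words with increasing first letters. We call these its {\it blocks}. A headed word has the form $yu_1\cdots u_l$, where $y$ is its first letter and the $u_i$ are the blocks of the remainder. Define its {\it height} to be $1$ if $l=0$, and otherwise to be one more than the largest height of the $u_i$.

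A headed word of height at least $h$ begins with a product of $h$ headed words with decreasing first letters. This is clear for $h=1$. For $h>1$, choose $u_i$ of height at least $h-1$, take $yu_1\cdots u_{i-1}$ as the first factor, and apply induction to $u_i$. Hence all blocks of a word which is not $m$-reducible have height at most $m-1$.

Let $\gamma_h(t)$ be the exponential generating function of the headed words of height at most $h$. A word is determined by the set of its blocks, so the words all of whose blocks have height at most $h$ are counted by $\exp(\gamma_h)$. Removing the first letter of a headed word shows that
\[
\gamma_0=0,\qquad\gamma_{h+1}'=\exp(\gamma_h),\qquad\gamma_{h+1}(0)=0.
\]
Thus every $\gamma_h$ is an entire function. Since $t_m(j)/j!$ is at most the $j$th Taylor coefficient of the entire function $\exp(\gamma_{m-1})$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem B}\label{subsec:B}
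We now show that the sets $Z_f(G)$ have no interior points near the identity. As in Proposition \ref{prop:density}, we perturb a tuple $x$ and work modulo the elements $x_i$.

\begin{prop}\label{prop:nowheredense}
Suppose that $\dim L_{N_0}\geq2C$, and let $\ell>N_0\log_2k$ be an integer. Then for every $f$ the set $Z_f(G)\cap G_{(\ell)}^k$ has empty interior.
\end{prop}

\begin{proof}
Suppose that $xV^k\subseteq Z_f(G)$, where $x\in G_{(\ell)}^k$ and $V$ is an open normal subgroup of $G$. Let $m=\deg f$. Let $N$ be of the form $2^iN_0$, and so large that $G_{(N)}\leq V$. By Corollary \ref{cor:growth}(i),
\begin{equation}\label{eq:e}
e:=\dim L_N\geq C\,2^{N/N_0}.
\end{equation}
Choose $w_1,\ldots,w_e\in G_{(N)}$ lifting a basis of $L_N$.

Let $E$ be the free pro-$p$ group on $\xi_1,\ldots,\xi_k,\eta_1,\ldots,\eta_e$. Then $\F_p\dbl E\dbr$ is the power series algebra in the variables $X_i=\xi_i-1$ and $Y_s=\eta_s-1$. Let
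\[
\pi\colon\F_p\dbl E\dbr\longrightarrow\F_p\dbl G\dbr
\]
be induced by $\xi_i\mapsto x_i$ and $\eta_s\mapsto w_s$. Call a monomial {\it bad} if it contains some $X_i$, or contains some $Y_s$ twice. The closed span $\bad$ of the bad monomials is a two-sided ideal. We order the letters by $Y_1<\cdots<Y_e$.

\medskip
\textit{Step 1:} We linearise $f$. Let $X_{i_1}\cdots X_{i_m}$ be a monomial occurring in $f$, with coefficient $c\neq0$. Take new variables $T_1,\ldots,T_m$. For $S\subseteq\{1,\ldots,m\}$, let $f_S(T_1,\ldots,T_m)$ be obtained from $f$ by the substitution
\[
X_i\longmapsto\sum_{a\in S,\ i_a=i}T_a.
\]
By inclusion and exclusion, the sum $\sum_S(-1)^{m-|S|}f_S$ consists of those terms of $f_{\{1,\ldots,m\}}$ which involve every $T_a$. Hence
\[
\tilde f:=c^{-1}\sum_S(-1)^{m-|S|}f_S=T_1\cdots T_m+\sum_{\sigma\neq1}c_\sigma\,T_{\sigma(1)}\cdots T_{\sigma(m)},
\]
where $\sigma$ runs over the non-trivial permutations of $\{1,\ldots,m\}$, and $c_\sigma\in\F_p$.

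\medskip
\textit{Step 2:} For a word $z=Y_{s_1}\cdots Y_{s_l}$, let $[z]=[\cdots[Y_{s_1},Y_{s_2}],\ldots,Y_{s_l}]$ be the left-normed ring commutator. Let $z_1,\ldots,z_m$ be non-empty words in the $Y_s$ such that $z_1\cdots z_m$ has no repeated letter. We claim that
\begin{equation}\label{eq:identity}
\tilde f([z_1],\ldots,[z_m])\in\ker\pi+\bad.
\end{equation}

Let $h_a\in E$ be the left-normed group commutator in the $\eta_s$ which corresponds to $z_a$. Its initial form is $[z_a]$. All other monomials of $h_a-1$ are longer words in the same letters, and so are bad. Thus $h_a\equiv1+[z_a]\bmod\bad$.

Fix $S\subseteq\{1,\ldots,m\}$, and let $v_i$ be the product, in any order, of the $h_a$ with $a\in S$ and $i_a=i$. The tuple $(\pi(\xi_iv_i))_i$ lies in $xV^k\subseteq Z_f(G)$. So there is $r\in F$ with initial form $f$ such that
\[
r(\xi_1v_1,\ldots,\xi_kv_k)-1\in\ker\pi.
\]
Modulo $\bad$, the element $\xi_iv_i-1$ is the sum of the $[z_a]$ with $a\in S$ and $i_a=i$, plus products of two or more of the $[z_a]$. A product of more than $m$ of the $[z_a]$ repeats a factor, and hence lies in $\bad$. Therefore
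\[
r(\xi_1v_1,\ldots,\xi_kv_k)-1\equiv f_S([z_1],\ldots,[z_m])\mod\bad.
\]
Taking the alternating sum over $S$ proves \eqref{eq:identity}.

\medskip
\textit{Step 3:} Let $\alpha z_1\cdots z_m\beta$ be an $m$-reducible word in the $Y_s$, written as in \S\ref{subsec:words}. Since $z_a$ is headed, $[z_a]$ is the sum of $z_a$ and a linear combination of reorderings of $z_a$ which begin with a smaller letter. Moreover, for $b>a$ every letter of $z_b$ is smaller than the first letter of $z_a$. Hence
\[
\alpha\,\tilde f([z_1],\ldots,[z_m])\,\beta
\]
is the sum of the given word and a linear combination of lexicographically smaller reorderings of it. By \eqref{eq:identity} and induction, every ordering of $j$ distinct letters $Y_s$ is congruent modulo $\ker\pi+\bad$ to a linear combination of orderings of the same letters which are not $m$-reducible.

\medskip
\textit{Step 4:} Fix a power $j$ of $2$. Give weight $\ell$ to each $X_i$, and weight $N$ to each $Y_s$. A monomial of weight greater than $jN$ is mapped by $\pi$ into the open ideal $I^{jN+1}$. The space $(L_N)^j$ is spanned by the images in $\F_p\dbl G\dbr/I^{jN+1}$ of the words of length $j$ in the $Y_s$. Thus Step 3 gives
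\begin{equation}\label{eq:upper}
\dim(L_N)^j\leq\binom ej\,t_m(j)+b_N,
\end{equation}
where $b_N$ is the number of bad monomials of weight at most $jN$.

Consider such a bad monomial, with exactly $h$ occurrences of letters $Y_s$. If $h=j$, it contains no $X_i$, and so it repeats a letter. There are at most $j^2e^{j-1}$ of these. If $h<j$, it has at most $(j-h)N/\ell$ occurrences of letters $X_i$, and its length is at most $jN$. By choosing the length, the positions of the $Y_s$, and then all the letters, we see that there are at most
\[
(jN)^{h+1}\,e^h\,k^{(j-h)N/\ell}
\]
of these. Consequently
\[
\frac{b_N}{e^j}\leq\frac{j^2}e+(jN)^j\sum_{h=0}^{j-1}\left(\frac{k^{N/\ell}}e\right)^{j-h}.
\]
By \eqref{eq:e} and the choice of $\ell$, the ratio $k^{N/\ell}/e$ decays exponentially in $N$. So $b_N/e^j\to0$ as $N\to\infty$ with $j$ fixed.

On the other hand, $\dim(L_N)^j\geq(e/C)^j$ by Corollary \ref{cor:growth}(i). Dividing \eqref{eq:upper} by $e^j$ and letting $N\to\infty$, we obtain
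\[
C^{-j}\leq t_m(j)/j!
\]
for every power $j$ of $2$. This contradicts Lemma \ref{lem:words}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose that $G$ is not $p$-adic analytic. By Corollary \ref{cor:growth}(ii) there is $N_0$ with $\dim L_{N_0}\geq2C$. Given $k$, choose $\ell>N_0\log_2k$ and put $U=G_{(\ell)}$. By Fact \ref{fact:Z}(i) and Proposition \ref{prop:nowheredense}, the union of the sets $Z_f(G)\cap U^k$ is meagre in $U^k$. By Fact \ref{fact:Z}(iii), every tuple outside this union generates a free pro-$p$ group of rank $k$. Such tuples exist by Baire's theorem.
\end{proof}

\subsection{Koszul cohomology and the cup product}
Recall that a connected graded $\F_p$-algebra $A$ is {\it Koszul} if $\Ext^i_A(\F_p,\F_p)$ is concentrated in internal degree $i$ for every $i$. We use two known results. The first is due to L.~Positselski and A.~Vishik. It is their main theorem, together with its proof, applied to the coalgebra of continuous functions $G\to\F_p$.

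\begin{thm}[\cite{pv}, \S3]\label{thm:pv}
Let $G$ be a finitely generated pro-$p$ group such that $H^\bullet(G,\F_p)$ is Koszul. Then $R=\gr\F_p\dbl G\dbr$ is Koszul, and $\Ext^\bullet_R(\F_p,\F_p)\cong H^\bullet(G,\F_p)$.
\end{thm}

\begin{thm}[\cite{sw}, Theorem 5.1.6]\label{thm:sw}
For $p$ odd, a finitely generated pro-$p$ group $G$ is powerful precisely when the cup product $\bigwedge^2H^1(G,\F_p)\to H^2(G,\F_p)$ is injective.
\end{thm}

\begin{proof}[Proof of Theorem C]
We may assume that $G\neq1$. Put $d=d(G)$. Since $p$ is odd and $H^\bullet(G,\F_p)$ is generated in degree one, this algebra is a quotient of the exterior algebra on $H^1(G,\F_p)$. Hence $n=\cd(G)\leq d$. By Theorem \ref{thm:pv}, $R$ has global dimension $n$. If the numbers $\dim L_i$ are unbounded, then Proposition \ref{prop:nowheredense} with $k=2$ and Baire's theorem give a non-abelian free pro-$p$ subgroup.

Suppose that they are bounded. Then the Hilbert series
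\[
h_R(t)=\prod_{i\geq1}\left(1+t^i+\cdots+t^{(p-1)i}\right)^{\dim L_i}
\]
converges for $|t|<1$. Since $R$ is Koszul, Theorem \ref{thm:pv} gives $h_R(t)P(t)=1$, where
\[
P(t)=\sum_{i=0}^n(-1)^i\dim H^i(G,\F_p)\,t^i=\prod_{i=1}^n(1-\lambda_it)
\]
for suitable complex numbers $\lambda_i$. So $P$ has no zero in the open unit disc, and $|\lambda_i|\leq1$ for all $i$. It follows that $d=\lambda_1+\cdots+\lambda_n\leq n$, and hence $d=n$.

We conclude as in \cite[Proposition 4.3]{quadrelli}. Every non-zero ideal of the exterior algebra on $H^1(G,\F_p)$ contains its component of degree $d$. As $H^d(G,\F_p)\neq0$, the cohomology of $G$ is the whole exterior algebra. By Theorem \ref{thm:sw}, $G$ is powerful. It is torsion-free because $\cd(G)$ is finite, and therefore it is uniform \cite[Theorem 4.5]{ddms}.
\end{proof}

\begin{rem}
For $p=2$, Theorems~B and \ref{thm:pv} show that a finitely generated pro-$2$ group of finite cohomological dimension with Koszul cohomology is $2$-adic analytic or contains a non-abelian free pro-$2$ subgroup.
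\end{rem}

\begin{rem}
The proof of Proposition \ref{prop:square} uses the internal grading to show that a certain cycle is not a boundary. For this reason it needs the global dimension of $\gr\F_p\dbl G\dbr$ to be finite. We do not know whether the conclusion of Theorem~C holds when $H^\bullet(G,\F_p)$ is only assumed to be quadratic.
\end{rem}

\end{document}
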